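\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\Gs}{\mathsf G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\ER}{Erd\H{o}s--R\'enyi}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ov}{Overlap}
\DeclareMathOperator{\SoS}{SoS}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A nearly optimal sum-of-squares lower bound for the maximal overlap of two \ER{} graphs}
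\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study upper bounds on the maximal overlap of two independent \ER{} graphs $\mathbf G(n,p)$ that can be certified by the sum-of-squares hierarchy. For $1/n\le p\le 1/2$ and $t$ up to a small power of $n$, we prove that the value at level $t$ exceeds the mean overlap by at least $n^2p/(t\log n)^{C}$. Thus $n^{o(1)}$ levels improve on the trivial bound, the number of edges, by a factor of at most $n^{o(1)}$. It follows that their worst-case integrality gap for maximum quadratic assignment is $n^{1/2-o(1)}$, which matches the known $O(\sqrt n)$ approximation. The lower bound also holds for graphs with correlation at most $(t\log n)^{-C}$.
\end{abstract}

\section{Introduction}

Let $G$ and $\Gs$ be graphs on $[n]=\{1,\dots,n\}$, identified with their adjacency matrices. For a permutation $\pi\in S_n$ put
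\[
\Ov(\pi)=\sum_{i<j}G_{i,j}\Gs_{\pi(i),\pi(j)},\qquad \OPT=\max_{\pi\in S_n}\Ov(\pi).
\]
Ding, Du and Gong \cite{DDG} proved that $\OPT=(1+o(1))\frac{n}{2\alpha-1}$ for two independent samples of $\mathbf G(n,n^{-\alpha})$ with $\alpha\in(1/2,1)$, and that a nearly optimal permutation can be found in polynomial time. Such a permutation certifies a lower bound on $\OPT$. We ask which \emph{upper} bounds can be certified. This is the task of proving that two given graphs have no hidden correlation, and we study it in the sum-of-squares hierarchy.

Let $P=(P_{i,a})_{i,a\in[n]}$ be indeterminates, standing for the entries of a permutation matrix. A \emph{pseudo-expectation of level $t$} is a linear functional $\pE$ on polynomials in $P$ of degree at most $2t$ such that $\pE[1]=1$, $\pE[f^2]\ge0$ whenever $\deg f\le t$, and $\pE[hf]=0$ whenever $\deg(hf)\le 2t$ and $h$ is one of
\begin{equation}\label{eq:constraints}
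P_{i,a}^2-P_{i,a},\quad P_{i,a}P_{i,b},\quad P_{a,i}P_{b,i}\quad(a\ne b),\qquad \sum_aP_{i,a}-1,\quad \sum_aP_{a,i}-1.
\end{equation}
We write $\Ov(P)=\sum_{i<j}\sum_{a\ne b}G_{i,j}\Gs_{a,b}P_{i,a}P_{j,b}$ and let $\SoS_t$ be the maximum of $\pE[\Ov(P)]$ over pseudo-expectations of level $t$. This is a semidefinite program of size $n^{O(t)}$. For $t\ge2$ we have $\OPT\le\SoS_t\le|E(G)|$. Our main result says that on random graphs the second inequality is close to an equality.

\begin{thm}\label{thm:main}
There is an absolute constant $C>0$ with the following property. Let $p=p(n)\in[1/n,1/2]$ and $t=t(n)\ge2$, and suppose that
\begin{equation}\label{eq:delta}
\delta:=(t\log n)^{-C}\ge n^{-1/3}.
\end{equation}
If $G,\Gs$ are independent samples of $\mathbf G(n,p)$, then
\[
\Pb\Big[\SoS_t\ge\binom n2p^2+\delta n^2p\Big]=1-o(1)\quad\text{as }n\to\infty.
\]
\end{thm}

\begin{cor}\label{cor:gap}
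\emph{(i)} Let $p=n^{-\alpha}$ with $\alpha\in(1/2,1)$ and let $2\le t\le n^{o(1)}$. For independent samples of $\mathbf G(n,p)$, with probability $1-o(1)$ we have $\SoS_t/\OPT=n^{1-\alpha-o(1)}$.

\emph{(ii)} Let $t\ge2$ satisfy \eqref{eq:delta}. For large $n$, the maximum of $\SoS_t/\OPT$ over all pairs of nonempty graphs on $[n]$ lies between $\delta\sqrt n/\log n$ and $O(\sqrt n)$. In particular, an integrality gap of $n^{1/2-\varepsilon}$ requires $n^{\Omega(\varepsilon)}$ levels.
\end{cor}

We say that $G,\Gs$ are \emph{$\rho$-correlated through $\pi^*\in S_n$} if the pairs $(G_{i,j},\Gs_{\pi^*(i),\pi^*(j)})$, $i<j$, are independent, each with $\mathrm{Bernoulli}(p)$ marginals and correlation coefficient $\rho$. Theorem~\ref{thm:main} is the case $\rho=0$ of the following statement.

\begin{thm}\label{thm:corr}
Let $p,t,\delta$ be as in Theorem~\ref{thm:main}, and let $G,\Gs$ be $\rho$-correlated through $\pi^*$ with $0\le\rho\le\delta$. With probability $1-o(1)$ there is a pseudo-expectation of level $t$ such that
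\[
\pE[\Ov(P)]\ge\binom n2p^2+\delta n^2p\qquad\text{and}\qquad \pE[P_{i,\pi^*(i)}]=0\ \text{ for all }i.
\]
\end{thm}

\begin{remark}
The overlap of $\pi^*$ concentrates around $\binom n2(p^2+\rho p(1-p))$. So for $\rho\le\delta$ the relaxation prefers a solution with no correct pair to the true matching. For $p=n^{-\alpha}$ with $\alpha\in(0,1)$ and $\rho=n^{-\varepsilon}$, it cannot be exact before level $n^{\Omega(\varepsilon)}$, although for small $\varepsilon$ the matching is statistically recoverable \cite{WXY,DD}.
\end{remark}

\begin{remark}
For $p=1/2$ the polynomial dependence on $t$ is necessary. Together with Proposition~\ref{prop:upper}, Theorem~\ref{thm:main} gives
\[
\frac{n^2}{2(t\log n)^{C}}\le \SoS_t-\frac14\binom n2\le O\Big(n^2\sqrt{\frac{\log n}{t}}\Big),
\]
whereas $\OPT-\frac14\binom n2=O(n^{3/2}\sqrt{\log n})$. We do not determine the best exponent $C$. Because of the logarithmic factor, our results also say nothing about constant correlation.
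\end{remark}

\subsection{Background and related results}

The work \cite{DDG} was motivated by the search for information--computation gaps, both for the maximal overlap and for matching correlated graphs. On the first problem, Du, Gong and Huang \cite{DGH} found the asymptotics of $\OPT$ on both sides of $p=\sqrt{\log n/n}$. In the dense regime they proved an overlap gap property and identified the threshold for online algorithms. These results concern the search for a good permutation. Corollary~\ref{cor:gap}(i) exhibits a polynomial gap for sum-of-squares certification in the very regime where search has no gap.

For correlated graphs, the statistical thresholds were found in \cite{WXY,DD}. Polynomial-time algorithms recover the matching at any constant correlation when the average degree is polynomial \cite{DL}, and above Otter's threshold in sparser graphs \cite{GMS,MWXY}. The main evidence for hardness at smaller correlation is the low-degree lower bound of Ding, Du and Li \cite{DDL}; see also \cite{Li}. Low-degree bounds are expected to predict the behavior of sum-of-squares \cite{HKP}, but we know of no general theorem that converts the former into the latter. To our knowledge, Theorem~\ref{thm:main} is the first lower bound for aligning \ER{} graphs that holds at every constant level of the hierarchy.

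In the worst case, maximizing the overlap is the unweighted maximum quadratic assignment problem. Makarychev, Manokaran and Sviridenko \cite{MMS} gave an $O(\sqrt n)$ approximation, also for nonnegative weights, by rounding a linear program. Polynomial sum-of-squares gaps were known through the special case of densest $k$-subgraph \cite{BCG}, for which Jones, Potechin, Rajendran and Xu \cite{JPRX} reached $n^{1/4-\varepsilon}$. A constant gap at a linear number of levels follows from the work of O'Donnell, Wright, Wu and Zhou on robust graph isomorphism \cite{OWWZ}. Corollary~\ref{cor:gap}(ii) shows that the correct exponent is $1/2$.

\subsection{An overview of our method}

We construct a pseudo-expectation on \emph{partial} matchings between one half of $G$ and the other half of $\Gs$. A partial matching between two disjoint sets defines an involution of $[n]$ whose matrix is an affine function of the matching. This takes care of the constraints \eqref{eq:constraints}.

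The moments are sums over small diagrams, following the pseudo-calibration method of Barak, Hopkins, Kelner, Kothari, Moitra and Potechin \cite{BHK}. We also take from \cite{BHK} the idea of cutting each diagram at its leftmost and rightmost minimal separators. For sparse graphs a separator should be measured by its number of vertices minus a multiple of its number of edges \cite{JPRTX,JPRX}. The same quantity governs extension counts \cite{Spencer}, and is called capacity in \cite{DDG}.

The cutting suggests a factorization $L^\top QL$ of the moment matrix with $Q$ close to the identity. There are two obstacles. The three pieces of a diagram are required to be disjoint, and the weight of a separator may be negative when some of its edges are missing from the graphs. In \cite{BHK,PR,JPRX} such errors are handled by factorizing repeatedly. Our problem has a further difficulty: a vertex of a diagram has one coordinate in each graph. Two pieces can collide in one graph only, and an edge can be missing from one graph only.

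Our argument has two new ingredients. First, we enlarge the range of $L$ so that it also records a set of collisions. The factorization is then exact up to truncation, and all harmful terms sit in one part $(Lf)_{\rm bad}$ of the vector $Lf$. We cut the diagrams in this part once more and obtain
\[
\|(Lf)_{\rm bad}\|\le\tfrac1{10}\|Lf\|.
\]
This single inequality replaces the recursion. Second, the matrices that appear in it are tensor products of two random matrices, whose norms are governed by two \emph{different} separators. Uncrossing these separators shows that the powers of $n$ never work against us. No conditioning on the absence of dense subgraphs is needed, and the only non-elementary tool in the lower bound is the matrix Rosenthal inequality.

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:corr}}

Throughout, $n$ is large, ``with high probability'' means with probability $1-o(1)$, and constants in $O(\cdot)$ are absolute. We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix. For $i\neq j$ let $\bar G_{i,j}=G_{i,j}-p$ and $\bar\Gs_{i,j}=\Gs_{i,j}-p$, and set the diagonal entries to zero.

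\subsection{Upper bounds}

Given a pseudo-expectation of level $t\ge2$, define a matrix indexed by unordered pairs by
\[
\Theta_{\{i,j\},\{a,b\}}=\pE[P_{i,a}P_{j,b}+P_{i,b}P_{j,a}].
\]
A monomial equals its square modulo \eqref{eq:constraints}, so $\Theta$ has nonnegative entries. Its rows and columns sum to one, and hence $\|\Theta\|\le1$. Viewing $\bar G,\bar\Gs$ as vectors indexed by pairs, we have
\begin{equation}\label{eq:center}
\pE[\Ov(P)]=\binom n2p^2+\bar G^\top\Theta\bar\Gs+p\sum_{i<j}(\bar G_{i,j}+\bar\Gs_{i,j}).
\end{equation}
The last term does not depend on $\pE$ and has second moment $O(n^2p^3)$.

The next bound is a standard application of correlation rounding \cite{BRS,YZ}. We include it for comparison.

\begin{proposition}\label{prop:upper}
For independent samples of $\mathbf G(n,p)$, with high probability we have $\SoS_t\le\binom n2p^2+O(n^2\sqrt{\log n/t})$ for all $2\le t\le n$.
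\end{proposition}
\begin{proof}
A pseudo-expectation of level $t$ defines consistent joint laws for any $t$ of the values $\pi(i)$. Let $i,j,i_1,i_2,\dots$ be independent and uniform in $[n]$. By the chain rule there is $s\le t-2$ for which the mutual information of $\pi(i)$ and $\pi(j)$ given $\pi(i_1),\dots,\pi(i_s)$ is on average at most $\log n/(t-1)$. By Pinsker's inequality, replacing the conditional laws of pairs by the products of their marginals changes $\bar G^\top\Theta\bar\Gs$ by $O(n^2\sqrt{\log n/t})$. The conditional marginals form a doubly stochastic matrix. By Birkhoff's theorem, the new value is thus at most
\[
\max_{\pi,\pi'\in S_n}\frac12\sum_{i,j}\bar G_{i,j}\bar\Gs_{\pi(i),\pi'(j)}.
\]
Given $\Gs$, Hoeffding's inequality and a union bound show that this is $O(n^{3/2}\sqrt{\log n})$ with high probability. We conclude by \eqref{eq:center}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
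Part (i) follows from Theorem~\ref{thm:main}, the bound $\SoS_t\le|E(G)|$ and the asymptotics of $\OPT$ in \cite{DDG}. For (ii), take independent graphs with $p=n^{-1/2}$. Each $\Ov(\pi)$ is binomial with mean at most $n/2$, so
\[
\Pb[\OPT\ge n\log n]\le n!\,\Big(\frac{e}{2\log n}\Big)^{n\log n}=o(1),
\]
while $\SoS_t\ge\delta n^{3/2}$ with high probability. Conversely, for any two graphs the moments of degree at most two of a pseudo-expectation of level $t\ge 2$ are feasible for the Adams--Johnson linear program. The value of that program is $O(\sqrt n)\cdot\OPT$ by \cite{MMS}.
\end{proof}

\subsection{Preliminaries of the construction}

Let $m=\lfloor n/2\rfloor$, $I_1=\{1,\dots,m\}$ and $I_2=\{m+1,\dots,2m\}$. After relabeling $\Gs$, we may assume that $\pi^*$ has no fixed point and that $\pi^*(I_1)=I_1$. Then the induced subgraphs $G^1=G[I_1]$ and $G^2=\Gs[I_2]$ are independent samples of $\mathbf G(m,p)$. Our construction uses only these two graphs. Set
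\begin{equation}\label{eq:parameters}
D=\lceil40t^2\log n\rceil,\qquad\kappa=D^{-C_0},\qquad\omega=\sqrt{(1-p)/p}=n^{\beta/2}.
\end{equation}
Here $C_0$ is a large absolute constant, and the last equality defines $\beta\ge0$. We prove the theorems with $C=9C_0+1$. Since $D\le(t\log n)^3$, we then have $n^{-1/3}\le\delta=o(\kappa^3)$.

A \emph{matching} is a set of points $v=(v^1,v^2)\in I_1\times I_2$, no two of which share a coordinate. A \emph{diagram} is a simple graph whose vertex set is a matching. We regard a graph $H$ as the set $V(H)\cup E(H)$. Thus $|H|$ counts both vertices and edges, and a matching is a diagram without edges. We let $\co(H)\subset I_1\cup I_2$ be the set of coordinates of the vertices of a diagram $H$. An edge $e=\{u,v\}$ has projections $e^i=\{u^i,v^i\}$ for $i=1,2$, and we put
\[
N_i(H)=\{e\in E(H):e^i\text{ is not an edge of }G^i\}.
\]
For $U\subset I_1\times I_2$, let $\Hc(U)$ be the set of diagrams that contain $U$ and have no isolated vertex outside $U$. It is empty unless $U$ is a matching.

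The \emph{capacity} of a graph is
\[
\Cp(H)=|V(H)|-\beta|E(H)|.
\]
For subgraphs $R,R'\subset H$, an \emph{$(R,R')$-separation} of $H$ is a pair $z=(X,Y)$ of subgraphs with $R\subset X$, $R'\subset Y$ and $X\cup Y=H$. Its \emph{separator} is $X\cap Y$, and we put $\Cp(z)=\Cp(X\cap Y)$. We call $z$ \emph{minimal} in a family if it has the least capacity in that family. Write $(X,Y)\le(X',Y')$ if $X\subset X'$ and $Y\supset Y'$. This makes the separations a lattice, with
\[
z\wedge z'=(X\cap X',Y\cup Y'),\qquad z\vee z'=(X\cup X',Y\cap Y').
\]
Since $\Cp(z)=\Cp(X)+\Cp(Y)-\Cp(H)$, we have
\begin{equation}\label{eq:modular}
\Cp(z)+\Cp(z')=\Cp(z\wedge z')+\Cp(z\vee z').
\end{equation}
Hence the minimal members of any nonempty sublattice are closed under $\wedge$ and $\vee$. We call the first and the last of them in the order $\le$ the \emph{leftmost} and the \emph{rightmost}.

We will use the following identifications without comment. Let $z=(X,Y)$ have separator $S$. The map $(X',Y')\mapsto(X',Y'\cap X)$ is a bijection from the separations below $z$ to the $(R,S)$-separations of $X$. The map $(X',Y')\mapsto(X'\cap Y,Y')$ is a bijection from those above $z$ to the $(S,R')$-separations of $Y$. Both maps preserve separators and the order.

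\begin{defn}
A diagram $\sigma\in\Hc(U)$ with a subgraph $S$ is an \emph{arm from $U$ to $S$} if $(\sigma,S)$ is its unique minimal $(U,S)$-separation.

A diagram $\tau$ with subgraphs $S,S'$ is a \emph{trunk between $S$ and $S'$} if it has no isolated vertex outside $S\cup S'$, and both $(S,\tau)$ and $(\tau,S')$ are minimal $(S,S')$-separations of $\tau$.
\end{defn}

We record three facts about arms.
\begin{itemize}
\item[(A1)] $\Cp(S)\le|U|$, with equality only if $\sigma=S=U$. Indeed, compare $(\sigma,S)$ with $(U,\sigma)$.
\item[(A2)] Every edge $e\in\sigma\setminus S$ has an endpoint outside $S$. Otherwise $(\sigma,S\cup\{e\})$ would be another separation of capacity at most $\Cp(S)$.
\item[(A3)] Minimality of $(\sigma,S)$ already implies that no vertex $v\in S\setminus U$ is isolated in $\sigma$. Otherwise $(\sigma\setminus\{v\},S)$ would have smaller capacity.
\end{itemize}

\begin{lemma}\label{lem:first-cut}
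Let $U,U'$ be matchings. Consider the tuples $(\sigma,S,\tau,S',\sigma')$ in which $\sigma$ is an arm from $U$ to $S$, $\sigma'$ is an arm from $U'$ to $S'$, $\tau$ is a trunk between $S$ and $S'$, and
\begin{equation}\label{eq:disjoint}
\co(\sigma)\setminus\co(S),\quad\co(\tau),\quad\co(\sigma')\setminus\co(S')\quad\text{are pairwise disjoint}.
\end{equation}
Taking the union $\sigma\cup\tau\cup\sigma'$ is a bijection from these tuples to $\Hc(U\cup U')$.
\end{lemma}
\begin{proof}
Given $H\in\Hc(U\cup U')$, let $z_1=(X_1,Y_1)$ and $z_2=(X_2,Y_2)$ be its leftmost and rightmost minimal $(U,U')$-separations, with separators $S$ and $S'$. Put $\sigma=X_1$, $\tau=Y_1\cap X_2$ and $\sigma'=Y_2$. The three minimality conditions follow by considering the separations below $z_1$, between $z_1$ and $z_2$, and above $z_2$. A vertex of one of the three pieces that is outside its separators has all its edges in that piece. With (A3), this gives the conditions on isolated vertices. Condition \eqref{eq:disjoint} holds because $V(H)$ is a matching.

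Conversely, take a tuple as in the statement. Its union $H$ lies in $\Hc(U\cup U')$. By \eqref{eq:disjoint} and (A2), the separations $z_1=(\sigma,\tau\cup\sigma')$ and $z_2=(\sigma\cup\tau,\sigma')$ have separators $S$ and $S'$, and $(\tau\cup\sigma')\cap(\sigma\cup\tau)=\tau$. Write $c=\Cp(S)=\Cp(S')$. For any $(U,U')$-separation $z$, two applications of \eqref{eq:modular} give
\[
\Cp(z)+2c=\Cp(z\wedge z_1)+\Cp\big((z\vee z_1)\wedge z_2\big)+\Cp(z\vee z_2).
\]
Each term on the right is at least $c$. The first equals $c$ only if $z\ge z_1$, and the last only if $z\le z_2$. So $z_1$ and $z_2$ are the leftmost and rightmost minimal separations, and the two constructions are inverse to each other.
\end{proof}

We now prepare the second cut. An \emph{index} is a pair $(S,W)$, where $S$ is a diagram with $|S|\le D$ and $W\subset(I_1\cup I_2)\setminus\co(S)$ has $|W|\le2D$. The set $W$ will record collisions. An index is \emph{good} if $W=N_1(S)=N_2(S)=\emptyset$, and \emph{bad} otherwise.

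Fix an index $(S',W')$ and a diagram $H$ with subgraphs $R$ and $S'$. An $(R,S')$-separation $(X,Y)$ of $H$ is \emph{$i$-admissible} if
\[
X\cap N_i(S')\subset R\qquad\text{and}\qquad\{v\in V(H):v^i\in W'\}\subset Y.
\]
It is \emph{admissible} if this holds for both $i=1$ and $i=2$. Each of these properties holds for $(R,H)$, is preserved by $\vee$, and passes from a separation to all separations below it.

\begin{defn}
A diagram $\gamma\supset S\cup S'$ is a \emph{tail from $S$ to $(S',W')$} if
\begin{itemize}
\item[(T1)] $\gamma$ has no isolated vertex outside $S$, $W'\subset\co(\gamma)$, and $S\cap N_i(S')=\emptyset$ for $i=1,2$;
\item[(T2)] $(S,\gamma)$ is minimal among the admissible $(S,S')$-separations of $\gamma$;
\item[(T3)] $(\gamma,S')$ is the unique minimal $(S,S')$-separation of $\gamma$.
\end{itemize}
\end{defn}

\begin{lemma}\label{lem:second-cut}
Fix a matching $U$ and an index $(S',W')$. Consider the triples $(\sigma,S,\gamma)$ in which $\sigma$ is an arm from $U$ to $S$, $\gamma$ is a tail from $S$ to $(S',W')$, and $\co(\sigma)\setminus\co(S)$ is disjoint from $\co(\gamma)$. Taking the union $\sigma\cup\gamma$ is a bijection from these triples to the arms $\sigma'$ from $U$ to $S'$ with $W'\subset\co(\sigma')$.
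\end{lemma}
\begin{proof}
Given $\sigma'$, let $z_0=(\sigma,\gamma)$ be the leftmost minimal member of the lattice of its admissible $(U,S')$-separations, and let $S=\sigma\cap\gamma$. Every separation strictly below $z_0$ is admissible, so it has larger capacity. With (A3), this shows that $\sigma$ is an arm. Condition (T1) holds because $z_0$ is admissible and $\sigma'\in\Hc(U)$. The admissible separations above $z_0$ correspond to the admissible $(S,S')$-separations of $\gamma$, which gives (T2). Finally, (T3) holds because $\sigma'$ is an arm.

Conversely, take a triple as in the statement and let $\sigma'=\sigma\cup\gamma\in\Hc(U)$. By (A2) and (T1), $z_0=(\sigma,\gamma)$ is admissible and has separator $S$. For any $(U,S')$-separation $z$ of $\sigma'$,
\[
\Cp(z)=\Cp(z\vee z_0)+\big[\Cp(z\wedge z_0)-\Cp(z_0)\big].
\]
Since $\sigma$ is an arm, the bracket is nonnegative and vanishes only if $z\ge z_0$. Now (T3) shows that $\sigma'$ is an arm from $U$ to $S'$, and (T2) shows that $z_0$ is its leftmost minimal admissible separation.
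\end{proof}

Trunks and tails share one property, and it is all that our norm estimate needs.

\begin{defn}\label{def:link}
A \emph{link} from an index $(S,W)$ to an index $(S',W')$ is a diagram $\gamma\supset S\cup S'$ with $|\gamma|\le D$ that has no isolated vertex outside $S\cup S'$, satisfies $W\setminus\co(\gamma)=W'\setminus\co(\gamma)$, and satisfies
\begin{equation}\label{eq:link}
\Cp(z_1)+\Cp(z_2)\ge\Cp(S)+\Cp(S')
\end{equation}
whenever $z_i$ is an $i$-admissible $(S,S')$-separation of $\gamma$ for $i=1,2$. Its \emph{excess} is $|\gamma\setminus S|+|\gamma\setminus S'|$.

The \emph{type} of a link consists of the number $|W|$ and the isomorphism class of the graph $\gamma$ with the following subsets marked: $S$, $S'$ and, for $i=1,2$, the sets $N_i(S')$, $\{v:v^i\in W\}$ and $\{v:v^i\in W'\}$.
\end{defn}

\begin{lemma}\label{lem:uncross}
Trunks and tails satisfy \eqref{eq:link}.
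\end{lemma}
\begin{proof}
In a trunk every separation has capacity at least $\Cp(S)=\Cp(S')$. In a tail, $z_1\wedge z_2$ lies below both $z_1$ and $z_2$, so it is admissible, and $\Cp(z_1\wedge z_2)\ge\Cp(S)$ by (T2). Also $\Cp(z_1\vee z_2)\ge\Cp(S')$ by (T3). Add the two inequalities and use \eqref{eq:modular}.
\end{proof}

\subsection{Description of the pseudo-expectation}\label{sec:description}

For a pair $a\subset I_i$ put $g^i_a=(G^i_a-p)/\sqrt{p(1-p)}$. These variables are independent, with mean zero and variance one. They equal $\omega$ on edges and $-1/\omega$ on non-edges. For a vertex $v$ and an edge $e$ of a diagram, define
\[
y_e=g^1_{e^1}g^2_{e^2},\qquad w(v)=\kappa/n,\qquad w(e)=\kappa y_e.
\]
The weight $w$ of a set of vertices and edges is the product of the weights of its elements. It is never zero.

For $v\in I_1\times I_2$, let $x_v$ be the function on matchings that indicates whether $v$ is present, and let $x_U=\prod_{v\in U}x_v$. As $U$ runs over the matchings, the functions $x_U$ form a basis of the functions on matchings. If $U$ is not a matching, then $x_U=0$. We may therefore define a linear functional by
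\begin{equation}\label{eq:Lambda}
\Lambda(x_U)=\sum_{H\in\Hc(U),\ |H|\le D}w(H).
\end{equation}
To a matching we associate the involution of $[n]$ that swaps $v^1$ and $v^2$ for each of its points $v$. Its matrix $P(x)$ has entries $P_{v^1,v^2}=P_{v^2,v^1}=x_v$, zeros at the other off-diagonal positions, and the diagonal entries that make each row sum to one. Our pseudo-expectation is
\begin{equation}\label{eq:pE}
\pE[f]=\Lambda\big(f(P(x))\big)/\Lambda(1).
\end{equation}
Since $P(x)$ is always a permutation matrix, $\pE$ annihilates the multiples of \eqref{eq:constraints}. By our choice of labels, $P_{i,\pi^*(i)}(x)=0$ for all $i$. The entries of $P(x)$ are affine in $x$, so positivity reduces to $\Lambda(1)>0$ and
\begin{equation}\label{eq:psd}
\Lambda(f^2)\ge0\quad\text{for all }f=\sum_{|U|\le t}f_Ux_U.
\end{equation}
From now on we identify such an $f$ with its vector of coefficients, indexed by matchings.

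\subsection{Analysis of the pseudo-expectation}

For $0\le\ell\le D$ we define a linear map $L_\ell$, whose values are vectors with one entry for each index, by
\begin{equation}\label{eq:L}
(L_\ell f)(S,W)=|w(S)|^{1/2}\sum_{|U|\le t}f_U\sum_{\substack{\sigma\text{ an arm from }U\text{ to }S\\|\sigma|=\ell,\ W\subset\co(\sigma)}}w(\sigma\setminus S).
\end{equation}
Let $L=\sum_{\ell\le D}L_\ell$. For $k\ge0$ and a function $\varepsilon$ from types to $[-1,1]$, define the matrix
\begin{equation}\label{eq:T}
T_k[\varepsilon]\big((S,W),(S',W')\big)=\sum_{\gamma}\varepsilon(\text{type of }\gamma)\,\frac{w(\gamma)}{|w(S)w(S')|^{1/2}},
\end{equation}
where $\gamma$ runs over the links of excess $k$ from $(S,W)$ to $(S',W')$. A link of excess zero has $\gamma=S=S'$ and $W=W'$. So $T_0[\varepsilon]$ is diagonal and has norm at most one.

The analysis rests on three propositions, which we prove in Section~\ref{sec:proofs}. Each holds once $C_0$ is large enough.

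\begin{proposition}\label{prop:links}
With high probability, $\|T_k[\varepsilon]\|\le16^{-k}$ for all $k\ge1$ and all $\varepsilon$.
\end{proposition}

\begin{proposition}\label{prop:arms}
With high probability, $\|L_\ell\|\le2^{-\ell}n^t$ for all $\ell\le D$, and $\|f\|\le n^{4t^2}\|Lf\|$ for all $f$.
\end{proposition}

\begin{proposition}\label{prop:value}
With high probability,
\[
\Lambda(1)=1+o(1)\qquad\text{and}\qquad\sum_ey_e\Lambda(x_e)=\big(\tfrac1{32}+o(1)\big)\kappa^3n^2,
\]
where $e$ runs over the matchings of size two.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:corr}]
We work on the events of the three propositions. By \eqref{eq:parameters} and Proposition~\ref{prop:arms},
\begin{equation}\label{eq:tiny}
2^{-D/2}n^{2t}\|f\|^2\le n^{-1}\|Lf\|^2\qquad\text{and}\qquad2^{-D/2}n^{t}\|f\|\le n^{-1}\|Lf\|.
\end{equation}
Let $(Lf)_{\rm bad}$ be the restriction of $Lf$ to the bad indices.

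\medskip\noindent\emph{Step 1: factorization.}
For finite sets $Z,Z',K$, the indicator that they are pairwise disjoint equals
\[
\sum_{W\subset Z,\ W'\subset Z'}(-1)^{|W|+|W'\cap K|}\,\one\{W\setminus K=W'\setminus K\}.
\]
This is inclusion--exclusion applied to $Z\cap K$, $Z'\cap K$ and $(Z\cap Z')\setminus K$. We expand $\Lambda(f^2)=\sum f_Uf_{U'}\Lambda(x_{U\cup U'})$ by Lemma~\ref{lem:first-cut}, and apply this identity to \eqref{eq:disjoint} with $K=\co(\tau)$. The diagram $\sigma\cup\tau\cup\sigma'$ has weight $w(\sigma\setminus S)w(\tau)w(\sigma'\setminus S')$ and size $|\sigma|+|\sigma'|+|\tau|-|S|-|S'|$. By Lemma~\ref{lem:uncross}, every trunk that occurs is a link from $(S,W)$ to $(S',W')$. Therefore
\[
\Lambda(f^2)=\sum_{\ell,\ell'\le D}\ \sum_{k\ge0}\big\langle L_\ell f,\ T_k[\varepsilon_{\ell,\ell'}]L_{\ell'}f\big\rangle,
\]
where
\[
\varepsilon=(-1)^{|W|+|W'\cap\co(\gamma)|}\one\{\gamma\text{ is a trunk}\},\qquad\varepsilon_{\ell,\ell'}=\varepsilon\cdot\one\{\ell+\ell'+|\gamma|-|S|-|S'|\le D\}.
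\]
These are functions of the type, and they agree on links of excess $k$ if $\ell+\ell'+k\le D$. Replacing $\varepsilon_{\ell,\ell'}$ by $\varepsilon$ thus changes the sum by at most
\[
n^{2t}\|f\|^2\sum_{\ell+\ell'+k>D}2^{-\ell-\ell'-k}\le40\cdot2^{-D/2}n^{2t}\|f\|^2.
\]
The diagonal matrix $T_0[\varepsilon]$ has entries $(-1)^{|W|}\sgn w(S)$, which equal $1$ at good indices. Also $\sum_{k\ge1}\|T_k[\varepsilon]\|\le1/15$. With \eqref{eq:tiny}, we obtain
\begin{equation}\label{eq:step1}
\Lambda(f^2)\ge\tfrac9{10}\|Lf\|^2-2\|(Lf)_{\rm bad}\|^2.
\end{equation}

\medskip\noindent\emph{Step 2: the bad part is small.}
Let $(S',W')$ be a bad index. We expand $(Lf)(S',W')$ by Lemma~\ref{lem:second-cut}. For $\sigma'=\sigma\cup\gamma$ we have $|\sigma'|=|\sigma|+|\gamma\setminus S|$ and
\[
|w(S')|^{1/2}w(\sigma'\setminus S')=\sgn w(S')\cdot|w(S)|^{1/2}w(\sigma\setminus S)\cdot\frac{w(\gamma)}{|w(S)w(S')|^{1/2}}.
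\]
The indicator that $\co(\sigma)\setminus\co(S)$ and $\co(\gamma)$ are disjoint is the sum of $(-1)^{|W|}$ over the subsets $W$ of their intersection. For each such $W$, the tail $\gamma$ is a link from $(S,W)$ to $(S',W')$ by Lemma~\ref{lem:uncross}. Its excess is positive: if $\gamma=S=S'$, then (T1) would force $(S',W')$ to be good. Hence
\[
(Lf)(S',W')=\sgn w(S')\sum_{\ell\le D}\ \sum_{k\ge1}\big(T_k[\eta_\ell]^\top L_\ell f\big)(S',W'),
\]
where
\[
\eta=(-1)^{|W|}\one\{\gamma\text{ is a tail from }S\text{ to }(S',W')\},\qquad\eta_\ell=\eta\cdot\one\{\ell+|\gamma\setminus S|\le D\}.
\]
Here we used that a link which is a tail has $W\subset\co(\gamma)$, because $W\setminus\co(\gamma)=W'\setminus\co(\gamma)=\emptyset$. Again $\eta_\ell$ and $\eta$ are functions of the type, and they agree on links of excess $k$ if $\ell+k\le D$. By \eqref{eq:tiny},
\[
\|(Lf)_{\rm bad}\|\le\tfrac1{15}\|Lf\|+n^t\|f\|\sum_{\ell+k>D}2^{-\ell-k}\le\tfrac1{10}\|Lf\|.
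\]
With \eqref{eq:step1}, this proves \eqref{eq:psd}. So \eqref{eq:pE} is a pseudo-expectation of level $t$.

\medskip\noindent\emph{Step 3: the value.}
Let $\mathcal F$ be the $\sigma$-field generated by $G^1$ and $G^2$. The matrix $\Theta$ and the event on which we work are $\mathcal F$-measurable. Write
\[
\bar G=a+a'+u,\qquad\bar\Gs=b+b'+v,
\]
where $a$ is the restriction of $\bar G$ to pairs in $I_1$, $b$ is the restriction of $\bar\Gs$ to pairs in $I_2$, and $a+a'$, $b+b'$ are the conditional expectations given $\mathcal F$. Then $\|a'\|=\rho\|b\|$ and $\|b'\|=\rho\|a\|$. With high probability $\|a\|^2,\|b\|^2\le n^2p$. Since $a^\top\Theta b=p(1-p)\sum_ey_e\Lambda(x_e)/\Lambda(1)$, Proposition~\ref{prop:value} gives
\[
(a+a')^\top\Theta(b+b')\ge\tfrac1{65}\kappa^3n^2p-3\rho n^2p.
\]
Given $\mathcal F$, the pairs $(u_e,v_{\pi^*(e)})$, where $e$ runs over the pairs in $[n]$, are independent. Their components are centered, bounded by one and nonnegatively correlated. So $(a+a')^\top\Theta v$ and $u^\top\Theta(b+b')$ are conditionally centered, with conditional variances at most $\|a+a'\|^2$ and $\|b+b'\|^2$. The term $u^\top\Theta v$ has nonnegative conditional mean. Each of its summands is correlated with at most one other, so its conditional variance is at most
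\[
2\sum_{e,e'}\Theta_{e,e'}^2\,\E[u_e^2\mid\mathcal F]\le2\,\E[\|u\|^2\mid\mathcal F].
\]
All three variance bounds have expectation $O(n^2p)$, and so does the square of the last term in \eqref{eq:center}. Since $p\ge1/n$ and $\kappa^3\ge n^{-1/3}$, we have $n\sqrt p=o(\kappa^3n^2p)$. Since also $\rho\le\delta=o(\kappa^3)$, Chebyshev's inequality and \eqref{eq:center} show that with high probability
\[
\pE[\Ov(P)]\ge\binom n2p^2+\tfrac1{70}\kappa^3n^2p\ge\binom n2p^2+\delta n^2p.\qedhere
\]
\end{proof}

\section{Complementary proofs}\label{sec:proofs}

\subsection{Proof of Proposition~\ref{prop:links}}

We need a norm bound for the graph matrices of one sparse random graph. Bounds of this form are due to \cite{AMP} in the dense case and to \cite{JPRTX,RT} in the sparse case. We give a proof in order to have the required uniformity. It iterates a linear inequality, as in \cite{BLNH}.

Fix $i\in\{1,2\}$, an integer $1\le k\le2D$, and sets $Z_0\subset Z\subset I_i$ with $|Z|\le3D$. Let $K$ be a simple graph whose vertex set is the disjoint union of $Z_0$ and a set $F$ of $r$ numbered \emph{free} vertices, with $r+|E(K)|\le k$. Let $A,B\subset F$ be such that every isolated free vertex lies in $A\cup B$. For maps $a:A\to I_i$ and $b:B\to I_i$ define
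\begin{equation}\label{eq:graph-matrix}
M(a,b)=\sum_{\psi}\prod_{e\in E(K)}g^i_{\psi(e)}.
\end{equation}
The sum is over injections $\psi:F\to I_i\setminus Z$ that agree with $a$ and $b$, extended by the identity on $Z_0$.

\begin{lemma}\label{lem:norm}
With high probability, all the matrices \eqref{eq:graph-matrix} satisfy
\[
\|M\|\le D^{O(k)}\max_zn^{(|V(K)|-\Cp(z))/2},
\]
where $z$ runs over the $(A\cup Z_0,B\cup Z_0)$-separations of $K$.
\end{lemma}
\begin{proof}
Let $q=4D^2$, let $\|\cdot\|_q$ be the Schatten norm, and put $[M]_q=(\E\|M\|_q^q)^{1/q}$. We use the matrix Rosenthal inequality \cite[Corollary 7.4]{MJCFT} in the following form, obtained by Hermitian dilation. If the $g_j$ are independent with mean zero, variance one and $|g_j|\le\omega$, and the $B_j$ are fixed matrices of the same size, then
\begin{equation}\label{eq:rosenthal}
\Big[\sum_jg_jB_j\Big]_q\le O(q)\big(\|B_{\rm vert}\|_q+\|B_{\rm hor}\|_q+\omega\|B_{\rm diag}\|_q\big).
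\end{equation}
Here $B_{\rm vert}$, $B_{\rm hor}$ and $B_{\rm diag}$ are formed by arranging the blocks $B_j$ vertically, horizontally and diagonally.

If $r\ge1$, color the elements of $I_i\setminus Z$ independently and uniformly by the free vertices. Restrict the sum in \eqref{eq:graph-matrix} to those $\psi$ that send every free vertex to an element of its own color. Then $M$ is $r^r$ times the average of the restricted matrices. So it suffices to bound $[\,\cdot\,]_q$ for a fixed coloring. Injectivity is now automatic, and different edges of $K$ use disjoint sets of variables.

Pick an edge $e$ of $K$, condition on the variables of the other edges, and apply \eqref{eq:rosenthal}. Up to zero rows and columns, each of the three block matrices is again a restricted matrix of the form \eqref{eq:graph-matrix}. The edge $e$ has been deleted, and its free endpoints have been added to $A$, to $B$, or to both, respectively. Accordingly we say that $e$ is assigned to the left, to the right, or to both sides. We take the $L^q$ norm over the other variables, use Minkowski's inequality, and repeat until no edge remains.

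This produces at most $3^k$ terms. In each of them the final sets $A^*,B^*$ cover $F$. The final matrix is a direct sum of at most $n^r$ all-ones blocks, each of norm at most $n^{|A^*\triangle B^*|/2}$. Let $X$ consist of $A^*\cup Z_0$ and the edges assigned to the left or to both sides. Define $Y$ in the same way from $B^*$ and the right side. Then $z=(X,Y)$ is a separation as in the statement, and the term is at most
\[
O(q)^k\,n^{r/q}\,n^{|A^*\triangle B^*|/2}\,\omega^{|E(X\cap Y)|}=O(q)^k\,n^{r/q}\,n^{(|V(K)|-\Cp(z))/2}.
\]
As $n^{r/q}\le2$, the claimed bound holds for $[M]_q$. By Markov's inequality, $\|M\|\le2[M]_q$ except with probability $2^{-q}$. There are at most $n^{20D}$ choices of $(i,k,Z,Z_0,K,A,B)$, and $n^{20D}2^{-q}=o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:links}]
Assume the event of Lemma~\ref{lem:norm}, and fix $\varepsilon$ and $1\le k\le2D$. There are no links of larger excess. We show that $\|T_k[\varepsilon]\|\le D^{O(k)}\kappa^{k/2}$, which suffices for large $C_0$.

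\medskip\noindent\emph{Step 1: fixing the common part.}
The \emph{core} of a link is the pair $(S_0,W_0)=(S\cap S',\,W\setminus\co(\gamma))$. We have $|\gamma\setminus S_0|\le k$, and each of $W\setminus W_0$ and $W'\setminus W_0$ has at most $2k$ elements. Split \eqref{eq:T} according to the core. Each row and each column is then nonzero in at most $(D+1)^k(2D+1)^{2k}$ of the summands. By Cauchy--Schwarz, $\|T_k[\varepsilon]\|$ is at most this number times the largest norm of a summand. So we may fix the core.

\medskip\noindent\emph{Step 2: fixing the pattern.}
Call the $r\le k$ vertices of $\gamma$ outside $S_0$ free, and number them in one of the $r!$ possible ways. Forget their coordinates, but keep the graph and all the marks of Definition~\ref{def:link}. We call the result a \emph{pattern}. Since $|\gamma\setminus S_0|\le k$, there are $D^{O(k)}$ patterns for the given core. The core and the pattern determine the type. By the triangle inequality, we may fix a pattern and drop the factor $\varepsilon/r!$.

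The numbered links with this pattern correspond to pairs $(\psi_1,\psi_2)$, where $\psi_i$ is an injection from the free vertices to $I_i\setminus(\co(S_0)\cup W_0)$. The only further condition is that $N_1(S')$ and $N_2(S')$ agree with their marks.

Let $A_i$ be the set of free vertices that lie in $S$ or are marked as having $v^i\in W$. Define $B_i$ in the same way from $S'$ and $W'$. The row $(S,W)$ is a function of $(\psi_1|_{A_1},\psi_2|_{A_2})$, and each row arises from at most $(k!)^2$ such pairs. The same holds for columns. At the cost of a factor $D^{O(k)}$, we may therefore index the rows by $(\psi_1|_{A_1},\psi_2|_{A_2})$ and the columns by $(\psi_1|_{B_1},\psi_2|_{B_2})$.

\medskip\noindent\emph{Step 3: the tensor product.}
Let $E'=E(S)\triangle E(S')$ and $E''=E(\gamma)\setminus E(S\cup S')$. Up to a sign that depends only on the row and a sign that depends only on the column, $w(\gamma)/|w(S)w(S')|^{1/2}$ equals
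\begin{equation}\label{eq:product}
\kappa^{k/2}\,n^{-|V(\gamma)|+(|V(S)|+|V(S')|)/2}\prod_{i=1,2}\Big(\prod_{e\in E'}|g^i_{e^i}|^{1/2}\prod_{e\in E''}g^i_{e^i}\Big).
\end{equation}
The signs do not affect the norm. If $e$ is marked as belonging to $N_i(S')\setminus S$, we replace $|g^i_{e^i}|^{1/2}$ by its value $\omega^{-1/2}$. For the other factors with $e\in E'$ we use the identity
\[
|g|^{1/2}=\omega^{-1/2}(c_0+c_1g)\quad\text{for }g\in\{\omega,-1/\omega\},
\]
where $c_1=(\omega-1)/(\omega+1/\omega)\in[0,1]$ and $c_0=1+c_1/\omega\in[1,2]$. The condition on $N_1(S')$ and $N_2(S')$ only selects certain columns. We now drop it, which cannot decrease the norm.

After expanding, the matrix is the prefactor in \eqref{eq:product} times a sum of at most $4^k$ tensor products $M_1\otimes M_2$, with coefficients at most $4^k\omega^{-|E'|}$. Here $M_i$ has the form \eqref{eq:graph-matrix}, with $A=A_i$, $B=B_i$, $Z_0=\co(S_0)\cap I_i$ and $Z=Z_0\cup(W_0\cap I_i)$. Its graph $K_i$ is obtained from $\gamma$ by deleting the edges of $S_0$, the edges marked as $N_i(S')\setminus S$, and possibly further edges of $E'$. Only edges of $S\cup S'$ are deleted, so every isolated free vertex lies in $A_i\cup B_i$.

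Let $(X,Y)$ be the separation of $K_i$ that attains the maximum in Lemma~\ref{lem:norm}. Then $z_i=(X\cup S,Y\cup S')$ is an $i$-admissible $(S,S')$-separation of $\gamma$. Its separator has the same vertices as $X\cap Y$, and at least $|E(S_0)|$ more edges. As $\beta\ge0$,
\[
\|M_i\|\le D^{O(k)}\,\omega^{-|E(S_0)|}\,n^{(|V(\gamma)|-\Cp(z_i))/2}.
\]
Finally, $|E'|+2|E(S_0)|=|E(S)|+|E(S')|$ and $\omega=n^{\beta/2}$. So each tensor product, with its coefficient and the prefactor, has norm at most
\[
D^{O(k)}\kappa^{k/2}\,n^{(\Cp(S)+\Cp(S')-\Cp(z_1)-\Cp(z_2))/2}.
\]
By \eqref{eq:link} the exponent of $n$ is at most zero, and the proof is complete.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:arms}}

Different diagrams can have the same projections, so their weights need not be orthogonal. The following substitute is enough.

\begin{lemma}\label{lem:second-moment}
For a matching $U$ and real numbers $(a_H)_{H\in\Hc(U)}$,
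\[
\E\Big(\sum_{H}a_H\prod_{e\in E(H)}y_e\Big)^2\le\sum_H|V(H)\setminus U|!\;a_H^2.
\]
\end{lemma}
\begin{proof}
Call $H$ and $H'$ equivalent if their edge sets have the same first projections and the same second projections. Distinct edges of a diagram have distinct $i$-th projections. So the expectation of the product of the two monomials is $1$ if $H$ and $H'$ are equivalent, and $0$ otherwise. Equivalent diagrams in $\Hc(U)$ have the same set of coordinates, and within a class a diagram is determined by its vertex set. Thus the class of $H$ has at most $|V(H)\setminus U|!$ members. Apply Cauchy--Schwarz in each class.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:arms}]
We bound the expected square of the Frobenius norm of $L_\ell$. By (A2), the factor $|w(S)|$ in \eqref{eq:L} is independent of the sum over $\sigma$. Since $\E|g^i_a|=2\sqrt{p(1-p)}\le2/\omega$,
\[
\E|w(S)|\le(\kappa/n)^{|V(S)|}(4\kappa n^{-\beta})^{|E(S)|}.
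\]
For each entry of $L_\ell$, apply Lemma~\ref{lem:second-moment} to the matching $U\cup V(S)$ and the diagrams $\sigma\setminus E(S)$. A quadruple $(U,S,W,\sigma)$ with $|V(\sigma)|=r$ then contributes at most
\[
r!\,(4\kappa)^\ell\,n^{-2r+\Cp(S)}\le r!\,(4\kappa)^\ell\,n^{-2r+t},
\]
where we used (A1). There are at most $n^{2r}D^{2\ell}/r!$ diagrams $\sigma$ of size $\ell$ with $r$ vertices, and at most $16^\ell$ choices of $(U,S,W)$ for each. Hence
\[
\E\|L_\ell\|_{\rm F}^2\le(\ell+1)(64D^2\kappa)^\ell n^t\le8^{-\ell}n^t.
\]
By Markov's inequality, $\sum_\ell4^\ell\|L_\ell\|_{\rm F}^2\le n^{2t}$ except with probability $2n^{-t}$. This gives the first claim, and also $\|L\|\le2n^t$.

For the second claim, let $f_j$ be the restriction of $f$ to the matchings of size $j$, and define $f_{>j}$ and $f_{\ge j}$ similarly. Let $S$ be a matching of size $j\le t$, so that $\Cp(S)=j$. By (A1), an arm from $U$ to $S$ either has $\sigma=U=S$ or has $|U|>j$. Therefore
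\[
(Lf)(S,\emptyset)=(\kappa/n)^{j/2}f_S+(Lf_{>j})(S,\emptyset).
\]
Since $\kappa\ge1/n$, this gives $\|f_j\|\le n^t\|Lf\|+2n^{2t}\|f_{>j}\|$, and so
\[
\|f_{\ge j}\|\le n^t\|Lf\|+3n^{2t}\|f_{>j}\|.
\]
Iterating from $j=t$ down to $j=0$ yields $\|f\|\le(t+1)n^t(3n^{2t})^t\|Lf\|\le n^{4t^2}\|Lf\|$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:value}}

Let $U$ be a matching with $|U|\le2$. Among the diagrams in $\Hc(U)$ of size at most $D+1$, at most $n^{2r}(2D)^{2s}/r!$ have $r$ vertices outside $U$ and $s$ edges. Let $\mathcal A$ be any deterministic family of such diagrams with $U\notin\mathcal A$. Lemma~\ref{lem:second-moment} gives
\begin{equation}\label{eq:small}
\E\Big(\sum_{H\in\mathcal A}w(H\setminus U)\Big)^2\le\sum_{r+s\ge1}\kappa^{2r}(2D\kappa)^{2s}=O(D^2\kappa^2)=o(1).
\end{equation}
Taking $U=\emptyset$ shows that $\Lambda(1)=1+o(1)$ with high probability.

Next, expand $\sum_ey_e\Lambda(x_e)$ by \eqref{eq:Lambda}. Let $\Sigma_1$ collect the terms in which $e$ is an edge of $H$, and let $\Sigma_0$ collect the others.

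In $\Sigma_0$ we add the edge $e$ to $H$. This gives
\[
\Sigma_0=\kappa^{-1}\sum_{H\in\Hc(\emptyset),\ |H|\le D+1}|E(H)|\,w(H).
\]
The same count as above shows that $\E\Sigma_0^2\le\kappa^{-2}\sum_{r\ge2,\,s\ge1}s^2\kappa^{2r}(2D\kappa)^{2s}=o(1)$.

In $\Sigma_1$ we remove the edge $e$ from $H$. This gives
\[
\Sigma_1=\frac{\kappa^3}{n^2}\sum_ey_e^2\,(1+R_e),
\]
where $R_e$ is a sum as in \eqref{eq:small}, with $U$ the two endpoints of $e$, over diagrams in which $e$ is not an edge. No other edge of a diagram shares a projection with $e$, so $R_e$ is independent of $y_e$. Hence $\E\sum_ey_e^2|R_e|=o(n^4)$. Finally, the numbers of edges of $G^1$ and $G^2$ are concentrated because $n^2p\to\infty$. So with high probability
\[
\sum_ey_e^2=2\prod_{i=1,2}\ \sum_{a\subset I_i,\,|a|=2}(g_a^i)^2=(2+o(1))\binom m2^2=\big(\tfrac1{32}+o(1)\big)n^4.
\]
Since $\kappa^3n^2\to\infty$, we conclude that $\Sigma_0+\Sigma_1=(\frac1{32}+o(1))\kappa^3n^2$ with high probability. \qed

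\end{document}
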